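# Cutoff for the switch chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The switch chain samples a graph with prescribed degrees by repeatedly exchanging the endpoints of two random edges. We determine its mixing time asymptotically on $d$-regular graphs for every $d=o(n)$: there is cutoff at $\frac12 m\log n$, where $m$ is the number of edges. The same holds for regular bipartite graphs, for regular digraphs, and for all degree sequences with maximum degree $n^{o(1)}$. We also prove Poincaré, modified log-Sobolev and log-Sobolev inequalities whenever the maximum degree is at most $c\sqrt m$. For regular graphs these have optimal order throughout the range $d\le cn$.

## 1. Introduction

We consider three models: simple graphs, simple bipartite graphs, and digraphs without loops or repeated arcs. A digraph is treated as a bipartite graph on two copies of its vertex set, in which the two copies of a vertex may not be joined. Fix a realizable degree sequence with $n$ vertices, $m$ edges, minimum degree $\delta\ge1$ and maximum degree $\Delta$.

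A step of the *switch chain* picks two distinct edges uniformly at random and re-pairs their endpoints. For graphs it picks one of the two re-pairings at random. In the other models it uses the one that respects the bipartition. The move is rejected if it creates a loop or a multiple edge. As in [TY1], steps occur at the times of a rate-one Poisson process. The uniform measure is reversible. We write $Q$ for the generator, $\mathcal E_Q$ for its Dirichlet form, and $t_{\rm mix}(\varepsilon)$ for the worst-case total variation mixing time.

**Previous results.** Polynomial mixing was proved for regular bipartite graphs by Kannan, Tetali and Vempala [KTV], for regular graphs by Cooper, Dyer and Greenhill [CDG], and for regular digraphs by Greenhill [G]. Greenhill and Sfragara [GS] proved it for $\Delta\le c\sqrt m$. Fu, Qin and Wang [FQW] recently proved it for all bipartite degree sequences, and [O] announces it for all graphical sequences. These bounds are polynomials of high degree.

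Cooper, Dyer and Greenhill conjectured the order $n\log n$ for fixed $d$. The best results in that direction are as follows.

* For regular bipartite graphs, Tikhomirov and Youssef [TY1] proved a Poincaré inequality with the optimal constant $O(nd)$ when $3\le d\le n^{1/1143}$. This gives $t_{\rm mix}=O((nd)^2\log n)$. For fixed $d$ they proved log-Sobolev [TY1] and modified log-Sobolev [TY2] inequalities of optimal order in $n$, and hence $t_{\rm mix}=O_d(n\log n)$.
* For graphs with $m\ge C\Delta^8$, Robertson [R] proved that the relaxation time is $O(m)$ and that $t_{\rm mix}=O(\Delta^2m\log m)$.

When $d=1$ the chain on bipartite graphs or graphs never rejects, and cutoff is known [DS, DH, OT]. To our knowledge, cutoff was not known for $d$-regular graphs with any $2\le d\le n/2$, and the order of the mixing time was not known for growing $d$.

**Theorem 1 (cutoff).** *In any of the three models, let $n\to\infty$ along degree sequences such that either*

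*(a) the sequence is $d$-regular with $1\le d=o(n)$, or*

*(b) $\Delta=n^{o(1)}$.*

*Then, for every fixed $\varepsilon\in(0,1)$,*
$$t_{\rm mix}(\varepsilon)=\big(\tfrac12+o(1)\big)\,m\log n .$$

Thus $d$-regular graphs on $n$ vertices mix at time $\frac14nd\log n$, and $d$-regular bipartite graphs on $n+n$ vertices mix at time $\frac12nd\log n$. For large $d$ this is not a coupon-collector time: at that time, of order $d$ of the original edges have never been selected.

**Theorem 2 (functional inequalities).** *There are absolute constants $c,C>0$ such that, in all three models, if $\Delta^2\le cm$ then every positive function $h$ satisfies*
$$\operatorname{Var}(h)\le Cm\,\mathcal E_Q(h,h),\qquad \operatorname{Ent}(h)\le Cm\,\mathcal E_Q(h,\log h),$$
$$\operatorname{Ent}(h^2)\le Cm\log(m/\delta^2)\,\mathcal E_Q(h,h).$$
*Consequently $t_{\rm mix}(\varepsilon)\le Cm\log(m/\varepsilon)$. For regular sequences in this range, all three constants have optimal order and $t_{\rm mix}(1/4)=\Theta(nd\log n)$.*

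We do not prove cutoff when $d$ is proportional to $n$, and Theorem 2 does not reach $d=n/2$.

**Method.** We do not compare with a chain on multigraphs. Instead we condition on a set of edges and study what one more edge reveals. For Theorem 2 we follow the martingale method of Lee and Yau [LY]. The new ingredient is a subcritical recursion that controls the effect of rejections (Lemma 4).

For Theorem 1 we track, for all $k$ at once, the $\chi^2$-distance of a random $k$-subset of the edges. These distances satisfy a hierarchy of differential inequalities (Proposition 7), whose error terms are bounded using a conditional form of Theorem 2.

Conditioning on edges is also the starting point of local-to-global arguments [AL, R]. The hierarchy is in the spirit of Lacker's work on propagation of chaos [L]. Lemma 3 is a switching estimate of the kind introduced by McKay [M].

Throughout, $C$ denotes an absolute constant that may change from line to line.

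## 2. Stubs and pinnings

Give each vertex as many *stubs* as its degree. A *pair* $e=uv$ is a set of two distinct stubs, lying on opposite sides in the bipartite models. Put $D_b=2b-1$ for graphs and $D_b=b$ otherwise. Each stub lies in $D:=D_m$ pairs.

A pair is *forbidden* if it would form a loop. Two pairs are *parallel* if they are disjoint and join the same vertices. A matching of stubs *blocks* $e$ if $e$ is forbidden or is parallel to one of its pairs. A matching is *simple* if it blocks none of its own pairs.

Let $\Omega$ be the set of simple perfect matchings, with uniform measure $\pi$. This measure projects to the uniform measure on graphs. A *graph function* is a function on $\Omega$ that depends only on the underlying graph.

For $\sigma\in\Omega$ and $e=uv$, let $\sigma u$ be the partner of $u$, and put $\sigma e=\{\sigma u,\sigma v\}$. Let $\sigma^e$ be obtained by replacing the edges at $u$ and $v$ with $e$ and $\sigma e$. In particular $\sigma^e=\sigma$ if $e\in\sigma$. Since $\sigma$ is simple, $e$ and $\sigma e$ are never parallel. Therefore
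$$B_e(\sigma):=\mathbf 1\{\sigma^e\notin\Omega\}=\mathbf 1\{\sigma\text{ blocks }e\text{ or }\sigma e\}.$$
Put $\nabla_eh(\sigma)=h(\sigma^e)-h(\sigma)$ if $B_e(\sigma)=0$, and $\nabla_eh(\sigma)=0$ otherwise. Define
$$Lh=\frac1{2D}\sum_e\nabla_eh .$$
Each nontrivial switch has the two labels $e$ and $\sigma e$, so it has rate $1/D$. On graph functions,
$$L=\frac{m(D-1)}{2D}\,Q. \tag{1}$$
**From now on time refers to $L$.** The cutoff time to be proved is then $\log n$.

A *pinning* is a subset $S$ of some $\sigma\in\Omega$, and such a $\sigma$ is a *completion* of $S$. We use the following notation.

* $b(S)=m-|S|$, $\ x_S=\mathbf 1\{S\subset\sigma\}$, $\ \pi(S)=\pi[x_S]$, and $S+e=S\cup\{e\}$.
* $\pi_S$ is the uniform measure on completions, with covariance $\operatorname{Cov}_S$ and entropy $\operatorname{Ent}_S$.
* A stub is *free* if $S$ does not cover it, and a pair is free if both its stubs are. A free pair $e$ is *available* if $S+e$ is simple.
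* $\delta(S)$ is the smallest positive number of free stubs at a vertex.
* $\mathcal E_S(g,h)=\frac1{4D_{b(S)}}\sum_{e\text{ free}}\pi_S[\nabla_eg\,\nabla_eh]$, and $\mathcal E=\mathcal E_\varnothing$.
* When a function $h\ge0$ is under consideration, $f(S)=\pi_S[h]$.

Let $\beta(S)$ be the least integer $\beta$ with the following two properties. Every completion of $S$ blocks at most $\beta$ free pairs through any given stub. Every free pair is parallel to at most $\beta$ free pairs.

The quantity $\beta(S)$ is nonincreasing in $S$, and $\beta(\varnothing)\le\Delta^2$. For every completion and every free stub $u$,
$$\sum_{w\text{ free}}B_{uw}\le2\beta(S). \tag{2}$$

Let $e=uv$ be free. The map $\sigma\mapsto(\sigma^e,\sigma u)$ has inverse $(\sigma',w)\mapsto(\sigma')^{uw}$. Hence, for any function $F$,
$$\pi_S\big[(1-B_e)F(\sigma,\sigma^e)\big]=\sum_w\pi_S\big[x_e(1-B_{uw})F(\sigma^{uw},\sigma)\big]. \tag{3}$$
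Here $w$ runs over the $D_{b}$ free stubs that form a pair with $u$, including $v$, and $b=b(S)$. Taking $F=1$ gives
$$\pi_S[1-B_e]=\pi_S(e)R_e\quad\text{for some }R_e\in[D_b-2\beta(S),\,D_b]. \tag{4}$$

Say that $S$ *rules out* a pair $e$ if $S$ blocks $e$, or if $S$ covers both stubs of $e$ and blocks $\sigma e$. In that case $B_e=1$ on all completions.

**Lemma 3.** *There is $c_1>0$ with the following property. Let $S_0\subset S$ be pinnings, let $b=b(S)\ge1$, and suppose $\kappa:=\beta(S_0)/b\le c_1$.*

*(a) If $e$ is free for $S_0$ and is not ruled out by $S$, then $\pi_S[B_e]\le C\kappa\le\frac12$.*

*(b) If $e$ is available for $S$, then $\frac12\le D_b\,\pi_S(e)\le2$.*

*Proof.* If $\beta(S_0)=0$, all the $B_e$ in question vanish, and (b) follows from (4). Otherwise $b\ge1/c_1$ is large. By (4), every free pair has probability at most $C/b$, and this remains true after pinning two more edges.

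For (a), reveal one at a time the partners of the uncovered stubs of $e$, if there are any. At most $\beta(S_0)$ values of the last partner cause $S$ to block $\sigma e$, so this happens with probability at most $C\kappa$. The revealed edges meet both $e$ and $\sigma e$, so they block neither. If $S$ does not block $\sigma e$, then $B_e=1$ requires the presence of one of at most $2\beta(S_0)$ free pairs parallel to $e$ or $\sigma e$. This too has probability at most $C\kappa$.

Part (b) follows from (a) and (4). ∎

Suppose Lemma 3 applies and $h\ge0$ is a graph function. Then $f(S+e)$ is the same for all available pairs $e$ joining two given vertices. If there is one such pair, there are at least $\delta(S)^2$, and they are mutually exclusive. So Lemma 3(b) gives
$$f(S+e)\le\frac{4b}{\delta(S)^2}\,f(S). \tag{5}$$

## 3. The information in one edge

Fix $h>0$ on $\Omega$, and define
$$\Theta(S,e)=\big(\sqrt{f(S+e)}-\sqrt{f(S)}\big)^2,\qquad \Gamma(S,e)=\frac{\operatorname{Cov}_S(h,B_e)^2}{f(S)} .$$
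We set $\Theta(S,e)=0$ if $e$ is not available.

**Lemma 4.** *There is $c_2>0$ such that, if $b=b(S_0)\ge1$ and $\kappa=\beta(S_0)/b\le c_2$, then*
$$\sum_e\Theta(S_0,e)\le C\,\mathcal F+\kappa\operatorname{Ent}_{S_0}(h),\qquad\text{where}\quad \mathcal F=\sum_{e\text{ free}}\pi_{S_0}\big[(\nabla_e\sqrt h)^2\big].$$

*Proof.* All pinnings in this proof contain $S_0$, and all pairs are free for $S_0$. We apply Lemma 3 only to pinnings $S$ with $b(S)\ge b/2$. Write $\beta=\beta(S_0)$.

A *load* is an array $q(S,e)\ge0$. Put
$$\|q\|=\max_{\sigma,e}\sum_{S\subset\sigma}q(S,e),\qquad \langle q,\Phi\rangle=\sum_{S,e}q(S,e)\,\pi_{S_0}(S)\,\Phi(S,e).$$

*Step 1: from $\Theta$ to $\Gamma$.* For $e=uv$ available for $S$, let
$$a=\pi_S[h\mid B_e=0],\qquad a'=\pi_S[h(\sigma^e)\mid B_e=0].$$
By (3), $a'=\pi_{S+e}[h\rho]/\pi_{S+e}[\rho]$, where $\rho=1-D_{b(S)}^{-1}\sum_wB_{uw}\in[\frac12,1]$. We record for later that
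$$a\le2f(S),\qquad a'\ge\tfrac12f(S+e). \tag{6}$$

We have $|a-f(S)|\le2|\operatorname{Cov}_S(h,B_e)|$ and $|a'-f(S+e)|\le2|\operatorname{Cov}_{S+e}(h,\rho)|$. The triangle inequality in $L^2$ gives $(\sqrt a-\sqrt{a'})^2\le2\pi_S[(\nabla_e\sqrt h)^2]$. Using $(\sqrt x-\sqrt y)^2\le(x-y)^2/y$, we obtain
$$\Theta(S,e)\le C\Big(\pi_S\big[(\nabla_e\sqrt h)^2\big]+\Gamma(S,e)+\frac1{D_{b(S)}}\sum_w\Gamma(S+e,uw)\Big). \tag{7}$$
If $\beta=0$, the $\Gamma$ terms vanish and the lemma follows. So assume $\beta\ge1$, which forces $b\ge1/c_2$.

Sum (7) against a load $q$. In the last term, use $\pi_{S_0}(S)/D_{b(S)}\le2\pi_{S_0}(S+e)$. Given $\sigma\supset S+e$ and the pair $uw$, there are at most two choices for $e=\{u,\sigma u\}$. Hence there is a load $q'$ with
$$\langle q,\Theta\rangle\le C\|q\|\,\mathcal F+\langle q',\Gamma\rangle,\qquad \|q'\|\le C\|q\|. \tag{8}$$

*Step 2: from $\Gamma$ back to $\Theta$.* We construct a load $q''$ with
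$$\langle q',\Gamma\rangle\le\langle q'',\Theta\rangle,\qquad\|q''\|\le C\kappa\|q'\|. \tag{9}$$
If $S$ rules out $e$, then $\Gamma(S,e)=0$, so we discard such $(S,e)$.

For the remaining $(S,e)$, we expand $B_e$ on the completions of $S$ as a signed sum of indicators $x_T$ of *witnesses* $T=(g_1,\dots,g_j)$, with $j\le4$. A witness first lists, in a fixed order, the edges at the uncovered stubs of $e$. We call these its *partner edges*. Together with $S$ they determine $\sigma e$.

If $S$ blocks $\sigma e$, the witness ends there. Otherwise it continues with one or two *blocking edges*, according to
$$B_e=\sum_{g\parallel e}x_g+\sum_{g'\parallel\sigma e}x_{g'}-\sum_{g\parallel e,\ g'\parallel\sigma e}x_gx_{g'} .$$
We keep only those $T$ for which $S+T$ is a pinning. A completion $\sigma$ contains at most $3B_e(\sigma)$ witnesses.

Now $\operatorname{Cov}_S(h,B_e)=\sum_T\pm\,\pi_S(T)\,(f(S+T)-f(S))$. Also $\sum_T\pi_S(T)(f(S+T)+f(S))\le6f(S)$. Cauchy–Schwarz and telescoping therefore give
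$$\Gamma(S,e)\le C\sum_T\pi_S(T)\sum_{i\le j}\Theta(S+g_1+\dots+g_{i-1},\,g_i).$$
Accordingly, let $q''(S',g)$ be $C$ times the sum of $q'(S,e)\,\pi_{S'}(g_i,\dots,g_j)$ over all $(S,e,T,i)$ with $S'=S+g_1+\dots+g_{i-1}$ and $g_i=g$. This gives the first part of (9).

To bound $\|q''\|$, fix $\sigma$ and $g$. For given $(S,e)$, the condition $S'\subset\sigma$ leaves only boundedly many prefixes $(g_1,\dots,g_{i-1})$. For each prefix, the sum of $\pi_{S'}(g_i,\dots,g_j)$ over all continuations is at most
$$3\,\pi_{S'}(g)\,\pi_{S'+g}[B_e]\le\frac Cb\,\pi_{S'+g}[B_e].$$
There are three cases.

* *$g$ is a blocking edge.* Then $g$ is parallel to $e$ or to $\sigma e$. This leaves at most $2\beta$ choices of $e$, each with weight at most $C/b$.
* *$g$ is a partner edge and $S'+g$ does not rule out $e$.* There are at most $4b$ pairs $e$ meeting $g$. Each has weight at most $C\kappa/b$, by Lemma 3(a).
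* *$g$ is a partner edge and $S'+g$ rules out $e$.* Neither $S$ nor a partner edge blocks $e$. So $g=uu'$ and $e=uv$, where $v$ is covered by $S'$ and $S$ blocks $\{u',\sigma v\}$. Then $\sigma$ also blocks this pair. This leaves at most $2\beta$ choices of $e$, each with weight at most $C/b$.

In each case the set of possible $e$ is contained in a set of the stated size that depends only on $\sigma$ and $g$. For each $e$, the sum of $q'(S,e)$ over $S\subset\sigma$ is at most $\|q'\|$. This proves (9).

*Step 3: iteration.* Start with the load equal to $1$ on all $(S_0,e)$ and $0$ elsewhere. Apply (8) and (9) alternately, $N=\lfloor b/10\rfloor$ times. Each round pins at most four more edges, so all pinnings that occur have $b(S)\ge b/2$. If $c_2$ is small, summing the geometric series gives
$$\sum_e\Theta(S_0,e)\le C\mathcal F+\langle q_N,\Theta\rangle,\qquad\|q_N\|\le(C\kappa)^N .$$

Let $\omega=(\sqrt h-\sqrt{f(S_0)})^2$, so that $\pi_{S_0}[\omega]\le\operatorname{Ent}_{S_0}(h)$. We have
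$$\Theta(S,e)\le2\pi_S[\omega]+2\pi_{S+e}[\omega]\le Cb\,\pi_S[\omega].$$
Hence $\langle q_N,\Theta\rangle\le Cb^3(C\kappa)^N\operatorname{Ent}_{S_0}(h)$. Since $b\ge1/c_2$, this is at most $\kappa\operatorname{Ent}_{S_0}(h)$ when $c_2$ is small. ∎

## 4. Functional inequalities

**Theorem 5.** *There is $c_0>0$ such that the following holds for every pinning $S$ with $\Delta^2\le c_0\,b(S)$. Every $h>0$ satisfies*
$$\operatorname{Ent}_S(h)\le C\,\mathcal E_S(h,\log h). \tag{10}$$
*Every graph function $h\ge0$ satisfies*
$$\operatorname{Ent}_S(h)\le C\log\big(b(S)/\delta(S)^2\big)\,\mathcal E_S(\sqrt h,\sqrt h). \tag{11}$$

*Proof.* By continuity we may assume $h>0$. Put $b_0=b(S)$ and $\delta_0=\delta(S)$. Sample $\sigma\sim\pi_S$ and reveal its unpinned edges in uniformly random order. This gives pinnings $S=S_{b_0}\subset S_{b_0-1}\subset\cdots$ with $b(S_b)=b$.

*One step.* Let $\psi(x)=x\log x-x+1$. At a pinning $T$ with $b(T)=b$, revealing the next edge lowers the expected conditional entropy by
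$$I(T)=\sum_e\frac{\pi_T(e)}b\,f(T)\,\psi\Big(\frac{f(T+e)}{f(T)}\Big).$$
Suppose $\beta(T)\le c_2b$. We use the elementary bound $\psi(x)\le C(1+\log_+x)(\sqrt x-1)^2$.

If $x=f(T+e)/f(T)\le8$, then $f(T)\psi(x)\le C\,\Theta(T,e)$. If $x>8$, then (6) and the convexity of $(a,a')\mapsto(a'-a)\log(a'/a)$ give
$$f(T)\psi(x)\le C(a'-a)\log(a'/a)\le C\,\pi_T[\nabla_eh\,\nabla_e\log h].$$
Since $(\nabla_e\sqrt h)^2\le\nabla_eh\,\nabla_e\log h$, Lemmas 3 and 4 yield
$$I(T)\le\frac C{b^2}\Big(\sum_{e\text{ free}}\pi_T[\nabla_eh\,\nabla_e\log h]+c_2\operatorname{Ent}_T(h)\Big). \tag{12}$$
For a graph function, using (5) instead, they yield
$$I(T)\le\frac C{b^2}\Big(1+\log_+\frac{4b}{\delta(T)^2}\Big)\Big(\sum_{e\text{ free}}\pi_T\big[(\nabla_e\sqrt h)^2\big]+c_2\operatorname{Ent}_T(h)\Big). \tag{13}$$
We may decrease $c_2$ without changing $C$. Fix it so that $Cc_2\sum_{b\ge1}b^{-2}(1+\log4b)\le\frac14$.

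*Bad pinnings are rare.* Call $S_b$ *bad* if $\beta(S_b)>c_2b$. Condition on $\sigma$. The unpinned edges of $S_b$ then form a uniform $b$-subset of $\sigma\setminus S$.

Call two edges of $\sigma$ *close* if $\sigma$ blocks a pair having one stub in each. An edge is close to at most $2\Delta^2$ others, and shares a vertex with at most $2\Delta$ others.

Let $r$ be the largest number of free stubs at a vertex. Then $\beta(S_b)$ is at most $(r-1)^2$ plus the largest number of free pairs through one stub that $S_b$ itself blocks. So if $S_b$ is bad, one of the following holds:

* some unpinned edge is close to at least $j_1=\lceil c_2b/4\rceil$ other unpinned edges;
* some unpinned edge shares a vertex with at least $j_2=\lceil\sqrt{c_2b/2}\,\rceil$ other unpinned edges.

By a union bound, the probability that some $S_b$ is bad is at most
$$\sum_{b=1}^{b_0}b\Big[\Big(\frac{6\Delta^2b}{j_1b_0}\Big)^{j_1}+\Big(\frac{6\Delta b}{j_2b_0}\Big)^{j_2}\Big]\le\sum_{b\ge1}b\big[(Cc_0)^{j_1}+(C\sqrt{c_0})^{j_2}\big].$$
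This is at most $\frac18$ if $c_0$ is small.

If $\delta_0>b_0^{1/4}$, we also call $S_b$ bad when $b\ge b_0^{7/8}$ and $\delta(S_b)<\delta_0b/(2b_0)$. By the Chernoff bound for sampling without replacement, this adds probability at most $2b_0^2\exp(-b_0^{1/8}/8)$. That is at most $\frac18$, since $b_0\ge1/c_0$.

Whether or not $\delta_0>b_0^{1/4}$, the logarithmic factor in (13) at a pinning that is not bad is bounded by a deterministic number $\ell_b\le1+\log4b$, where
$$\sum_{b\le b_0}\ell_b\le Cb_0\log(b_0/\delta_0^2). \tag{14}$$
Indeed, if $\delta_0\le b_0^{1/4}$ or $b<b_0^{7/8}$, use $\delta(S_b)\ge1$. In the remaining case use $4b/\delta(S_b)^2\le16(b_0/\delta_0^2)(b_0/b)$.

*Summation.* Stop revealing at the first bad pinning, if there is one. For every pinning $T\supset S$,
$$\operatorname{Ent}_T(h)\le\pi_T\big[f(S)\,\psi(h/f(S))\big].$$
The integrand is nonnegative and has $\pi_S$-mean $\operatorname{Ent}_S(h)$. For every $\sigma$, the conditional probability of stopping is at most $\frac14$. So the expected entropy left at the end is at most $\frac14\operatorname{Ent}_S(h)$.

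Since $\mathbb E\operatorname{Ent}_{S_b}(h)\le\operatorname{Ent}_S(h)$, the entropy terms in (12) or (13) contribute at most another $\frac14\operatorname{Ent}_S(h)$.

Finally, given $\sigma$, a free pair $e\notin\sigma$ remains free for $S_b$ with probability at most $(b/b_0)^2$. Summing (12) over $b$ therefore gives
$$\tfrac12\operatorname{Ent}_S(h)\le\frac C{b_0}\sum_{e\text{ free}}\pi_S[\nabla_eh\,\nabla_e\log h],$$
which is (10). In the same way, (13) and (14) give (11). ∎

Take $S=\varnothing$ and use (1). This proves the two entropy inequalities of Theorem 2. The Poincaré inequality follows by applying (10) to $1+s\varphi$ and letting $s\to0$.

By (10), relative entropy decays at a constant rate, and initially it is at most $m\log(2m)$. Pinsker's inequality then gives the mixing bound of Theorem 2. Optimality is proved in Section 8.

## 5. Rejections carry little information

**Lemma 6.** *Let $S$ be a pinning with $b=b(S)\ge\Delta^2/c_0$, and let $h\ge0$ be a graph function. Then*
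$$\sum_g\operatorname{Cov}_S(h,B_g)^2\le C\,\frac mb\,\Delta^2f(S)\operatorname{Ent}_S(h), \tag{15}$$
$$\sum_{e\text{ available}}\pi_S(e)^2\sum_{g:\,g\cap e\ne\varnothing}\operatorname{Cov}_{S+e}(h,B_g)^2\le C\,\frac mb\,\frac{\Delta^2}{\delta(S)^2}\,f(S)\operatorname{Ent}_S(h). \tag{16}$$
*Here $g$ ranges over all pairs, free or not.*

*Proof.* Suppose that functions $\varphi_j$ on the completions of $S$, with $|\varphi_j|\le1$, satisfy the following two conditions.

(i) Every switch changes the vector $(\varphi_j)_j$ by at most $C\Delta^2$ in $\ell^1$.

(ii) From any state, at most $Cm$ switches change a given $\varphi_j$.

For a unit vector $\alpha$, let $\varphi=\sum_j\alpha_j\varphi_j$. By Cauchy–Schwarz, $\sum_{e\text{ free}}(\nabla_e\varphi)^2\le C\Delta^2m$ everywhere. So (10) gives
$$\operatorname{Ent}_S(e^{s\varphi})\le Cs^2\,(m/b)\,\Delta^2\,\pi_S[e^{s\varphi}].$$
Herbst's argument (see [BT]) turns this into $\log\pi_S[e^{s(\varphi-\pi_S\varphi)}]\le Cs^2(m/b)\Delta^2$. Apply the variational formula for entropy, and optimize over $s$ and $\alpha$. The result is
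$$\sum_j\operatorname{Cov}_S(h,\varphi_j)^2\le C\,(m/b)\,\Delta^2f(S)\operatorname{Ent}_S(h). \tag{17}$$

We check (i) and (ii) for the family $(B_g)$. A switch involves four stubs. By (2), at most $C\Delta^2$ pairs $g$ meeting these stubs have $B_g=1$ before or after the switch. For any other $g$, the pair $\sigma g$ is unchanged, and $B_g$ changes only if $g$ or $\sigma g$ is parallel to a removed or created edge. This proves (i).

To change $B_g$, a switch must either remove one of at most four edges, or create one of at most $2\Delta^2\le 2m$ pairs. The edges are those meeting $g$ and those parallel to $g$ or $\sigma g$. The pairs are those parallel to $g$ or $\sigma g$. This proves (ii), and hence (15).

For (16), take an ordered pair of vertices $(i,j)$ and a stub $v$. Define
$$\varphi_{ijv}=\sum_{u,u'}x_{uu'}\big(B_{uv}-\pi_{S+uu'}[B_{uv}]\big).$$
The sum is over available pairs $uu'$ not containing $v$, with $u$ at $i$ and $u'$ at $j$, such that $uv$ is a pair. At most one term is nonzero at any state.

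If a switch removes or creates an edge between $i$ and $j$, then $\sum_v|\varphi_{ijv}|\le4\Delta^2$ both before and after the switch, by (2). There are at most eight such $(i,j)$. The total change of all the other $\varphi_{ijv}$ is at most twice that of $(B_g)$. So (i) holds.

A change of $\varphi_{ijv}$ requires removing or creating an edge between $i$ and $j$, or changing the one relevant $B_{uv}$. So (ii) holds.

Each term of $\varphi_{ijv}$ has covariance $\pi_S(uu')\operatorname{Cov}_{S+uu'}(h,B_{uv})$ with $h$. These covariances are all equal, as one sees by permuting the free stubs other than $v$ at $i$ and at $j$. A nonempty sum has at least $\delta(S)^2/2$ terms. Hence the left side of (16) is at most $2\delta(S)^{-2}\sum_{i,j,v}\operatorname{Cov}_S(h,\varphi_{ijv})^2$. Now apply (17). ∎

## 6. A hierarchy of differential inequalities

In this section and the next we assume
$$p:=\Delta^2/m\to0,\qquad \log(\Delta/\delta)=o(\ell),\quad\text{where }\ell:=\log(1/p). \tag{H}$$
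Both cases of Theorem 1 satisfy (H). Call a positive quantity *tame* if its logarithm is $o(\ell)$. Fix $\varepsilon\in(0,\frac1{100})$. All statements are meant for sufficiently large $n$.

Put
$$\eta=\lceil m/\ell^2\rceil/m,\qquad K=(1-\eta)m,\qquad\vartheta=m^{-2}.$$
Then $\eta$ is tame and $p/\eta\to0$. So Lemma 3 (with $S_0=\varnothing$), Theorem 5 and Lemma 6 apply to every pinning of size at most $K$.

If $\delta\ge\log^4m$, let $\mathcal G$ be the family of pinnings that leave at least $\eta\delta/2$ free stubs at every vertex. Otherwise, let $\mathcal G$ consist of all pinnings. This family has three properties.

1. It contains $\varnothing$ and is closed under taking subsets. Membership depends only on the set of covered stubs.
2. For every $\sigma$ and every $k\le K$, a uniform $k$-subset of $\sigma$ lies in $\mathcal G$ with probability at least $1-\vartheta$. This follows from the Chernoff bound, since $\ell\le\log m$.
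3. There is a tame $\zeta\ge1$ such that $\Delta/\delta(S)\le\zeta$ for all $S\in\mathcal G$ with $|S|\le K$. In the first case take $\zeta=2\Delta/(\eta\delta)$. In the second, (H) gives $\Delta=m^{o(1)}$, so $\ell\sim\log m$ and $\zeta=\Delta$ works.

Let $h=h_t=e^{tL}h_0$, where $h_0$ is a graph function and a probability density with respect to $\pi$. Let $\mathbb E_k$ denote expectation over a uniform $k$-subset $S$ of $\sigma\sim\pi$. Thus $S$ has law $\pi(S)/\binom mk$. Define
$$Z_k(t)=\mathbb E_k\big[\mathbf 1_{\mathcal G}(S)f(S)^2\big],\qquad\Lambda(t)=\log\pi[h_t^2].$$
Then $Z_0=1$, and $(1-\vartheta)^2\le Z_k\le e^\Lambda$ for $k\le K$.

Apply Jensen's inequality with the weights $\mathbf 1_{\mathcal G}(S)f(S)h(\sigma)$, whose total mass is $Z_k$. It gives
$$\mathbb E_k\big[\mathbf 1_{\mathcal G}\,f(S)\operatorname{Ent}_S(h)\big]\le Z_k\log(e^\Lambda/Z_k)\le Z_k(\Lambda+3\vartheta). \tag{18}$$

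**Proposition 7.** *Let $r_k=kD_{m-k+1}/D$. There is a tame $A\ge1$, independent of $h_0$, such that for $1\le k\le K$,*
$$Z_k'\le-2(1-\varepsilon)\,r_k\,(Z_k-Z_{k-1})+A\min(p,k/m)\max(Z_k,Z_{k-1})\,(\Lambda+3\vartheta). \tag{19}$$
*Moreover,*
$$\Lambda'\le-8\,(\Lambda-\log Z_K-2\vartheta)_+ . \tag{20}$$

*Proof of (19).* By reversibility,
$$Z_k'=2\binom mk^{-1}\sum_{S\in\mathcal G,\ |S|=k}f(S)\,\pi[h\,Lx_S].$$
A switch changes $x_S$ by creating or removing one or two pairs of $S$. Therefore
$$D\,\pi[h\,Lx_S]=\sum_{e\in S}\pi(S-e)\,J_e(S-e)+\sum_{S'}J(S,S'). \tag{21}$$
In the first sum, for $e=uv$ free for $T$ and with $w$ as in (3),
$$J_e(T)=\pi_T\Big[h\,(1-B_e)-h\,x_e\sum_w(1-B_{uw})\Big].$$
The term $w=v$ cancels the contribution of $\sigma\ni e$ to the first term.

In the second sum, $S'$ runs over the simple matchings obtained by re-pairing two edges of $S$. With $g\in S'\setminus S$ and $g'\in S\setminus S'$,
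$$J(S,S')=\pi[h\,x_{S'}(1-B_{g'})]-\pi[h\,x_S(1-B_g)].$$

We bound both contributions in terms of
$$V=\mathbb E_k\Big[\mathbf 1_{\mathcal G}\sum_{g\text{ not free}}\operatorname{Cov}_S(h,B_g)^2\Big].$$

*Two-edge terms.* Put $W=\pi[x_S(1-B_g)]=\pi[x_{S'}(1-B_{g'})]$. Since $S'$ is simple, $S$ does not rule out $g$. So Lemma 3(a) shows that $S'$ is a pinning and, by symmetry, that $W\ge\frac12\max(\pi(S),\pi(S'))$. We have
$$J(S,S')=W\big(f(S')-f(S)\big)+\pi(S)\operatorname{Cov}_S(h,B_g)-\pi(S')\operatorname{Cov}_{S'}(h,B_{g'}).$$
Completing the square gives
$$\big(f(S)-f(S')\big)J(S,S')\le\pi(S)\operatorname{Cov}_S(h,B_g)^2+\pi(S')\operatorname{Cov}_{S'}(h,B_{g'})^2 .$$
Now $J$ is antisymmetric, and $S\in\mathcal G$ if and only if $S'\in\mathcal G$. Hence these terms contribute at most $2V/D$ to $Z_k'$.

*One-edge terms.* Let $b=m-k+1$, and fix $T\in\mathcal G$ with $|T|=k-1$. For available $e$, abbreviate
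$$f=f(T),\quad f_e=f(T+e),\quad F_e=\mathbf 1_{\mathcal G}(T+e)f_e,\quad \pi_e=\pi_T(e),\quad J_e=J_e(T).$$
The one-edge terms contribute
$$\frac{2k}{Db}\,\mathbb E_{k-1}\Big[\mathbf 1_{\mathcal G}\sum_eF_eJ_e\Big] \tag{22}$$
to $Z_k'$. If $e$ is free but not available, then $J_e(T)=0$. We have three identities:
$$\sum_e\pi_e=b,\qquad\sum_e\pi_e(f_e-f)=0,\qquad\sum_eJ_e=0. \tag{23}$$
For the last one, note that $\sum_w(1-B_{uw})$ takes the same value at $u$ and at $\sigma u$. Its sum over the unpinned edges of $\sigma$ is therefore $\sum_{e\text{ free}}(1-B_e)$.

Write $s_e=\operatorname{Cov}_T(h,B_e)$ and $s_{e,w}=\operatorname{Cov}_{T+e}(h,B_{uw})$. By (4),
$$J_e=-\pi_eR_e(f_e-f)-s_e+\pi_e\sum_ws_{e,w},\qquad R_e\ge(1-\varepsilon/2)D_b .$$
We claim that
$$(F_e-f)J_e\le-(1-\varepsilon)D_b\pi_e\big[F_e^2-f^2-2f(f_e-f)\big]+\frac C\varepsilon\Big(s_e^2+\mathbf 1_{\mathcal G}(T+e)\,\pi_e\sum_ws_{e,w}^2\Big). \tag{24}$$

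If $T+e\in\mathcal G$, the square bracket equals $(f_e-f)^2$. Then (24) follows from Young's inequality, Cauchy–Schwarz in $w$, and $\frac12\le D_b\pi_e\le2$.

If $T+e\notin\mathcal G$, the bracket equals $f^2-2ff_e$. Since $h\ge0$, the definition of $J_e$ gives
$$-fJ_e\le-\pi_eR_ef^2+fs_e+D_b\pi_eff_e .$$
Young's inequality applied to $fs_e$ again gives (24).

Sum (24) over $e$, use (23), and insert the result in (22). Adding the two-edge terms, we obtain
$$Z_k'\le-2(1-\varepsilon)r_k(Z_k-Z_{k-1})+\frac{Ck}{\varepsilon mb}\,\mathbb E_{k-1}\Big[\mathbf 1_{\mathcal G}\sum_es_e^2\Big]+\frac C{\varepsilon m}V .$$

*The error terms.* By (15) and (18), the middle term is at most
$$\frac{C}{\varepsilon\eta^2}\,p\,\frac km\,Z_{k-1}(\Lambda+3\vartheta).$$
The same two estimates give $V/m\le C\eta^{-1}p\,Z_k(\Lambda+3\vartheta)$.

For a second bound on $V$, single out an edge of $S$ that meets $g$, and use $1/b\le4\pi_e$. By (16) and (18),
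$$V\le4k\,\mathbb E_{k-1}\Big[\mathbf 1_{\mathcal G}\sum_e\pi_e^2\sum_{g\cap e\ne\varnothing}\operatorname{Cov}_{T+e}(h,B_g)^2\Big]\le\frac{Ck\zeta^2}\eta\,Z_{k-1}(\Lambda+3\vartheta).$$
This proves (19) with $A=C\zeta^2/(\varepsilon\eta^2)$.

*Proof of (20).* For $S\in\mathcal G$ of size $K$, the logarithm in (11) is at most $\log(\zeta^2/p)\le2\ell$. Given $\sigma$, a pair $e\notin\sigma$ is free with probability at most $\eta^2$. Hence
$$\mathbb E_K\big[\mathbf 1_{\mathcal G}\operatorname{Ent}_S(h^2)\big]\le C\ell\,\mathbb E_K\big[\mathcal E_S(h,h)\big]\le C\ell\eta\,\mathcal E(h,h).$$

By Jensen's inequality, $\operatorname{Ent}_S(h^2)\ge\pi_S[h^2]\log(\pi_S[h^2]/f(S)^2)$. By the log-sum inequality, the left side above is therefore at least $U\log(U/Z_K)$, where
$$U=\mathbb E_K\big[\mathbf 1_{\mathcal G}\,\pi_S[h^2]\big]\ge\max\big(Z_K,\,(1-\vartheta)e^\Lambda\big).$$
Since $\Lambda'=-2e^{-\Lambda}\mathcal E(h,h)$ and $\ell\eta\to0$, (20) follows. ∎

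## 7. The upper bound in Theorem 1

We show that under (H) the chain mixes by time $(1+o(1))\log n$. Set
$$\gamma=2-10\varepsilon,\qquad A_1=\frac A\varepsilon,\qquad H_1=\frac{\varepsilon\eta^2m}{2A_1},\qquad\alpha_1=\frac{\eta H_1}{8m},\qquad\Lambda_0=\frac{\varepsilon\alpha_1m}{4A}.$$
The quantities $A_1$, $H_1/m$, $\alpha_1$ and $\Lambda_0/m$ are tame. Also $\alpha_1\le1$, $\Lambda_0<H_1$ and $\Lambda_0\to\infty$.

**Burn-in.** Start from any graph. By (10), after time $o(\log m)=o(\log n)$ the density $h$ satisfies $\operatorname{Ent}(h)\le\Lambda_0/\log m$. Since $\pi[h\log_+h]\le\operatorname{Ent}(h)+1$, the event $\{\log h>\Lambda_0/2\}$ has probability $o(1)$ under $h\pi$.

Condition on the complement of this event, call the resulting density $h_0$, and restart the clock. This changes all later laws by $o(1)$ in total variation. Now $\Lambda(t)\le\Lambda_0$ for all $t\ge0$.

By (5), for $1\le k\le K$,
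$$Z_k(0)\le\max_{S\in\mathcal G,\,|S|=k}f(S)<e^{k\alpha_0},\qquad\text{where }\alpha_0:=1+\log(4\zeta^2/p)=(1+o(1))\ell .$$

We use (19) in the following form. If $\log Z_k-\log Z_{k-1}\ge s\ge0$, then
$$(\log Z_k)'\le-2(1-\varepsilon)\,r_k\,(1-e^{-s})+A\min(p,k/m)(\Lambda+3\vartheta). \tag{25}$$

**First phase.** Let $\alpha(t)$ solve $\alpha'=-\gamma(1-e^{-\alpha})$ with $\alpha(0)=\alpha_0$. Explicitly, $e^{\alpha}-1=(e^{\alpha_0}-1)e^{-\gamma t}$. So $\alpha$ reaches $\alpha_1$ at a time
$$t_1\le\frac{\alpha_0+\log(1/\alpha_1)}\gamma=(1+o(1))\frac\ell\gamma .$$
We claim that $\log Z_k<k\alpha$ on $[0,t_1]$ for all $1\le k\le K$.

Suppose not, and consider the first time at which equality holds for some $k$. Then $k\alpha\le\Lambda_0$, so $k\le\varepsilon m$ and $r_k\ge(1-\varepsilon)k$. Apply (25) with $s=\alpha$. Its last term is at most
$$2A\Lambda_0k/m=\varepsilon k\alpha_1/2\le\varepsilon k(1-e^{-\alpha}).$$
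Hence $(\log Z_k)'\le-(2-5\varepsilon)k(1-e^{-\alpha})<k\alpha'$. This is impossible at a first time of equality.

**Second phase.** Define
$$y_k=\frac k{m-k},\qquad G(y)=\frac\eta4\,y+A_1\min\big(y,\ p^\varepsilon y^{1-\varepsilon}\big),\qquad H(t)=H_1e^{-\gamma(t-t_1)} .$$
The function $G$ is increasing, concave and $2A_1$-Lipschitz. Its one-sided derivatives are at least $(1-\varepsilon)G(y)/y$, and $G(y)\ge A_1\min(p,y)$. Since $y_K\le1/\eta$ and $A_1/\eta$ is tame, $G(y_K)\le\frac12$.

We claim that for $t\ge t_1$, as long as $H\ge1/m$,
$$\Lambda<H\qquad\text{and}\qquad\log Z_k<H\,G(y_k)\quad(1\le k\le K).$$
At time $t_1$ this holds by the first phase and the choice of constants. Consider a first time of equality.

If $\Lambda=H$, then (20) gives $\Lambda'\le-8(H/2-2\vartheta)\le-3H<H'$, which is impossible.

Suppose instead that $\log Z_k=HG(y_k)$. Apply (25) with $s=H\,(G(y_k)-G(y_{k-1}))$. With $b=m-k+1$, we have
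$$y_k-y_{k-1}=\frac m{(m-k)b}\le\frac1{\eta^2m},\qquad r_k\,\frac{y_k-y_{k-1}}{y_k}=\frac{mD_b}{bD}\ge1-\varepsilon .$$
The first relation gives $s\le\varepsilon$, so $1-e^{-s}\ge(1-\varepsilon)s$. The second, with the concavity of $G$, gives $r_ks\ge(1-\varepsilon)^2HG(y_k)$. The last term of (25) is at most $2AH\min(p,y_k)\le2\varepsilon HG(y_k)$. Therefore
$$(\log Z_k)'\le-\big(2(1-\varepsilon)^4-2\varepsilon\big)HG(y_k)<H'G(y_k),$$
which is again impossible. This proves the claim.

Run the second phase until $H=1/\log m$. This takes time at most $(1+o(1))\gamma^{-1}\log m$. At that point $\pi[h^2]\to1$, so the total variation distance is $o(1)$. The total time is at most
$$o(\log n)+(1+o(1))\frac{\ell+\log m}\gamma\le\Big(\frac2\gamma+o(1)\Big)\log n,$$
because $\ell+\log m=2\log(m/\Delta)\le2\log n$. Since $\varepsilon$ was arbitrary, (1) gives the upper bound in Theorem 1. ∎

## 8. Lower bounds

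Fix $\varepsilon\in(0,1)$ and put $t=(1-\varepsilon)\log n$. We show that the worst-case distance at time $t$ tends to $1$.

### Maximum degree $n^{o(1)}$

Place the edges in $m$ slots, and let switched edges inherit the slots of the edges they replace. Each slot is selected at rate at most $1$, and each pair of slots at rate $O(1/m)$, independently of the state.

The number of slots never selected has mean at least $me^{-t}\ge n^\varepsilon/2$. Its second moment is $1+o(1)$ times its squared mean. So with high probability at least $n^\varepsilon/4$ of the initial edges are present at time $t$.

Under $\pi$, the expected number of initial edges present is at most $2\Delta^2=n^{o(1)}$, by Lemma 3(b). Markov's inequality completes this case.

### Regular sequences

Here we assume only $d^2\le c_0m$. We work with symmetric matrices indexed by the vertices, using both copies in the case of digraphs, and with the Frobenius norm. Let $X$ be the adjacency matrix, and let $F$ be the indicator matrix of the forbidden positions. Let $U$ be the all-ones matrix for graphs, and the complete bipartite adjacency matrix otherwise.

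The row sums of $U$ equal some $\nu\in\{n,n/2\}$. Those of $Y=X+F$ equal some $d'\in\{d,d+1\}$. A *cell* is a position at which $U-F$ equals $1$.

**The drift is nearly linear.** An empty cell $ij$ is filled by $d^2-(XYX)_{ij}$ switches. An occupied cell is emptied by
$$\big((U-Y)X(U-Y)\big)_{ij}=\nu d-2dd'+(YXY)_{ij}$$
switches. So on cells,
$$D\,LX_{ij}=d^2-D\lambda X_{ij}-(X^3)_{ij}-(XFX)_{ij}-X_{ij}(YXY-XYX)_{ij}, \tag{26}$$
where $\lambda=(\nu d+d^2-2dd')/D\in[\frac12,1]$.

The entries of $YXY-XYX$ are $O(d)$. The entries of $XFX$ are at most $d$, and its row sums are at most $d^2$. Hence the last two terms of (26) have squared norm at most $Cnd^3$.

Put $M=X-(d/\nu)U$. Then $X^3-M^3$ is constant, and each column of $M$ has squared norm at most $d$. A switch therefore changes $M^2$ by at most $C\sqrt d$ in norm. The Poincaré inequality gives
$$\sum_{i,j}\operatorname{Var}\big((M^2)_{ij}\big)\le Cmd .$$
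The diagonal entries of $M^2$ are at most $d$ and its row sums vanish. By symmetry, its off-diagonal entries have mean $O(d/n)$. Thus $\pi[\|M^2\|^2]\le Cnd^2$.

A switch changes $M^3$ in norm by at most $C(d+\sum_v\|M^2\mathbf e_v\|)$, where $v$ runs over the vertices involved. Each vertex is involved at rate at most $d$. The Poincaré inequality now gives
$$\sum_{i,j}\operatorname{Var}\big((M^3)_{ij}\big)\le C\big(md^2+d\,\pi[\|M^2\|^2]\big)\le Cnd^3 .$$
So $\chi=X-\pi[X]$ satisfies
$$L\chi=-\lambda\chi+\xi,\qquad\text{where}\quad\pi[\|\xi\|^2]\le Cnd^3/D^2\le Cd/n. \tag{27}$$

**The test statistic.** By symmetry, every cell is occupied with the same probability $p_0=O(d/n)$. For graphs $x,y$ put
$$W(x,y)=\langle\chi(x),\chi(y)\rangle=2|x\cap y|-2mp_0 .$$
For fixed $x$, a switch changes $W(x,y)$ by $O(1)$. Such changes occur at rate at most $|x\cap y|+d^2$. By the Poincaré inequality, $W(x,\cdot)$ has mean $0$ and variance $O(d^2)$ under $\pi$.

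Run the chain $(X_s)$ from $X_0\sim\pi$, and put $W_s=W(X_0,X_s)$. Then $W_0=2m(1-p_0)\ge\frac32m$. By (27), for a martingale $N$,
$$W_s=e^{-\lambda s}W_0+\int_0^se^{-\lambda(s-r)}\langle\chi(X_0),\xi(X_r)\rangle\,dr+\int_0^se^{-\lambda(s-r)}\,dN_r .$$

By stationarity and Cauchy–Schwarz, the first integral has $L^1$ norm at most $C\sqrt{md/n}\le Cd$. Taking expectations gives $\mathbb E|X_0\cap X_s|\le C(me^{-\lambda s}+d^2)$. By the bound on the jump rate, the second integral then has variance at most $C(me^{-\lambda s}+d^2)$.

Let $a=me^{-\lambda t}$, so that $a\ge dn^\varepsilon/2$. The estimates above give $\mathbb P(W_t\ge a)\to1$. On the other hand, $\pi(W(x,\cdot)\ge a)\le Cn^{-2\varepsilon}$ for every $x$. So the distance at time $t$ tends to $1$, even from most starting graphs.

This completes the proof of Theorem 1, and gives $t_{\rm mix}(1/4)=\Omega(nd\log n)$ in Theorem 2.

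Finally, the indicator of one cell has variance $p_0(1-p_0)$, entropy $p_0\log(1/p_0)$, and $\mathcal E$-energy at most $p_0$. This is the test function used in [TY1]. By (1), the Poincaré and log-Sobolev constants of $Q$ are $\Omega(m)$ and $\Omega(m\log(n/d))$. The modified log-Sobolev constant is at least half the Poincaré constant. This completes the proof of Theorem 2. ∎
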